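\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill Q.E.D.\medskip}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cB}{{\cal B}}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\VQP}{\mathrm{VQP}}
\newcommand{\Jet}{\mathrm{Jet}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}
\title{Small circuits for limits of constant depth circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A limit of polynomials with small circuits is not known to have a small circuit
itself. Mulmuley identified this as the main obstacle to efficient Noether
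normalization. We remove it, up to a quasi-polynomial, for circuits of any
constant depth. Earlier results of this kind required bounded top fan-in or
powers of linear forms, already at depth three. We prove the following.
\smallskip

(1) In characteristic zero, every limit of constant depth circuits of size $s$
is computed exactly by a circuit of size quasi-polynomial in $s$.

(2) The same is true in every characteristic $p>0$, if the limit has degree less
than $p$ in each variable. In particular, it is true for all multilinear limits.

(3) In characteristic zero, efficiently computable equations for general
circuits would give circuits of size $2^{n^{o(1)}}$ for the entire closure of VP.
\smallskip

By the last result, a $2^{n^{\epsilon}}$ separation of VP from its closure would
rule out algebraic natural proofs.
\end{abstract}

\section{Introduction}\label{sintro}

Geometric complexity theory replaces the set of polynomials that have small
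circuits by its Zariski closure. The gain is that the tools of algebraic geometry
become available. The price is that new points appear on the boundary, and little
is known about their complexity. One can compute a boundary point exactly by
interpolating along a curve that approaches it. But the general bound on the
order of such a curve is exponential \cite{burg}, and so is the resulting
circuit. The problem of doing better is called {\em debordering}; cf.\
\cite{GMQ} and the survey \cite{DL}.

Mulmuley \cite{GCT5} met this problem in his study of Noether's Normalization
Lemma (NNL) for explicit varieties. He showed that NNL for the orbit closure of
the determinant amounts to finding a hitting set for all of its points, including
those on the boundary. He conjectured that some boundary points have no circuits
of polynomial size. He regarded them as the root of the difficulty shared by NNL
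and the lower bound problems; cf.\ Section 11 in \cite{GCT5}.

There has been much progress around this question since then. The complexity of
NNL has come down to PSPACE \cite{FS,GSS}, and then to the counting hierarchy
\cite{BSTW,AHPS}. Superpolynomial lower bounds were proved for constant depth
circuits \cite{LST}, and very recently for general circuits; cf.\ the account in
\cite{raz}. These results do not give small circuits for boundary points. Nor do
they show that such circuits fail to exist, since the lower bound arguments apply
equally to limits.

Debordering has succeeded for narrower classes. Limits of sums of powers of
linear forms have small branching programs \cite{BDI}. Dutta, Dwivedi, and Saxena
\cite{DDS} proved the same for limits of depth three circuits with {\em constant}
top fan-in. Their bound for size $s$ and top fan-in $k$ is $s^{2^{O(k)}}$, which
says nothing once $k$ is a large multiple of $\log s$. Limits do add power in
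this model, even when $k=2$ \cite{kumar}. For unbounded top fan-in the problem
concerns the secant varieties of the Chow variety, which are among the basic
explicit varieties of \cite{GCT5} (Section 5.1.2 therein). We know of no
sub-exponential bound for them in the literature.

This article gives a quasi-polynomial bound for these varieties, and for their
analogues at every constant depth. The depth may even grow slowly. Mulmuley's
conjecture itself, which places no restriction on depth, remains open. We show
that a strong form of it implies the algebraic natural proofs barrier.

\medskip
\noindent{\bf Notation:} The base field $K$ is algebraically closed, of
characteristic $p\ge0$. Logarithms are to the base two. For a vector $\nu$ of
non-negative integers, $|\nu|$ is the sum of its entries. The Hasse derivative
$\partial^{(\nu)}f$ is the coefficient of $\varepsilon^\nu$ in
$f(x+\varepsilon)$.

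\subsection{The boundary in constant depth}\label{sboundary}

The leaves of a {\em circuit} are variables and constants. Its sum gates compute
$K$-linear combinations, and its product gates compute products. Both have
unbounded fan-in. The {\em size} is the number of vertices and edges. The
{\em product-depth} is the largest number of product gates on a path. Thus depth
three ($\Sigma\Pi\Sigma$) circuits have product-depth one. We write $L(f)$ for
the least size of a circuit, of any depth, that computes $f$ exactly.

Let $x=(x_1,\ldots,x_n)$ and $s\ge n$. A circuit of size $\le s$ and
product-depth $\le h$ computes a polynomial of degree $\le s^h$. Let $W[s,h]$ be
the Zariski closure of the set of these polynomials. Over $\mathbb C$, it
consists of their coefficient-wise limits.

Call $f\in K[x]$ {\em reduced} if $p=0$, or if $f$ has degree less than $p$ in
each variable. A multilinear polynomial is reduced in every characteristic.

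\begin{theorem}\label{tmain}
There is an absolute constant $C$ such that, for all $s\ge4$ and $h\ge1$, every
reduced $f\in W[s,h]$ satisfies
\[ L(f)\le 2^{(\log s)^{C^h}}. \]
\end{theorem}

The approximating circuits need not be homogeneous, multilinear, or reduced.
Nothing is assumed about their constants or the order of approximation. The bound
is quasi-polynomial in $s$ for constant $h$. It is $2^{s^{o(1)}}$ for
$h\le c\log\log s$, where $c>0$ is a small absolute constant.

For NNL, the theorem removes the distinction drawn in \cite{GCT5} between the
standard black-box derandomization hypothesis, which concerns circuits, and the
strengthened one, which concerns their limits. In the terminology of that paper:

\begin{cor}\label{cnnl}
Let $p=0$. Let $\{W_n\}$ be an explicit family of varieties whose defining
circuits have constant depth. Then the polynomial associated with each point of
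$W_n$ has a circuit of quasi-polynomial size. Consequently, the standard
black-box derandomization hypothesis gives a separating, strict quasi-e.s.o.p.\
for $W_n$.
\end{cor}

\subsection{Equations vs.\ limits}\label{snatural}

Half of the proof of Theorem~\ref{tmain} works for all circuits. Say that
circuits of size $\lambda(m)$ {\em have efficient equations} if the following
holds for all large $m$. On the space of forms of degree $m$ in $m$ variables,
there is a non-zero polynomial of degree and circuit size $2^{O(m)}$ that
vanishes at every form $g$ with $L(g)\le\lambda(m)$. This space has dimension
$2^{\Theta(m)}$. So such a polynomial is an algebraic natural proof, as
introduced in \cite{FSV,GKSS1}.

As usual, $\overline{\VP}$ is the class of families $\{f_n\}$ of $\poly(n)$
degree that are limits of circuits of $\poly(n)$ size. The class $\VQP$ consists
of the families with $\poly(n)$ degree and $\poly(n)$ variables that have
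circuits of quasi-polynomial size.

\begin{theorem}\label{tnatural}
Let $p=0$, and suppose that circuits of size $\lambda(m)$ have efficient
equations.

\noindent(a) If $\lambda(m)=m^{\omega(1)}$, then every family in
$\overline{\VP}$ has circuits of size $2^{n^{o(1)}}$.

\noindent(b) If $\lambda(m)=2^{m^{\Omega(1)}}$, then
$\overline{\VP}\subseteq\VQP$.
\end{theorem}

\subsection{Proof technique}\label{stechnique}

We never follow a curve to the boundary. Instead we find a differential equation
that holds on the whole closure, and solve it.

Let $\cX$ be the space of forms of degree $d$ in
$\zeta=(\zeta_1,\ldots,\zeta_m)$, and let $[g]_d$ denote the part of $g$ of
degree $d$ in $\zeta$. The {\em jets} of $f\in K[x]$ are the elements of
\begin{equation}\label{ejet}
\Jet(f)=\{\,[f(\xi+\gamma\zeta)]_d \ :\ \xi\in K^n,\ \gamma\in K^{n\times m}\,\}
\subseteq\cX .
\end{equation}
For constant $h$, both $d$ and $m$ will be poly-logarithmic in $s$.

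The first step is to show that a certain matrix, linear in the jet, has low rank
whenever $f\in W[s,h]$. The matrix is a variant of the shifted partial
derivatives of \cite{GKKS4}. The analysis rests on the imbalance principle of
Limaye, Srinivasan, and Tavenas \cite{LST}. That principle was freed from
set-multilinearization in \cite{AGKST}, and the resulting lower bounds were
extended to all fields in \cite{forbes}. The reductions used in \cite{LST} lose a
factor exponential in a power of $d$, which is too much for our choice of $d$. We
avoid this loss by factoring the inputs of each product gate into bihomogeneous
pieces, as one does for Witt vectors.

The second step turns the rank bound into an equation with non-zero gradient at
some jet. It uses the kernel-and-image argument that compares commutative and
non-commutative rank \cite{FR,BJP}. No multiple root is ever extracted. This is
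why the proof survives in small characteristic.

The third step reads the equation as a partial differential equation for $f$.
From it we derive a first order system, of quasi-polynomial size, and integrate
the system one variable at a time. The closest earlier argument is that of Guo,
Kumar, Saptharishi, and Solomon \cite{GKSS2}, who rebuild a polynomial from a
circuit that annihilates its derivatives. The use of a lower bound technique to
build circuits goes back to the learning algorithms of \cite{CIKK,KS}. Solving an
equation for the coordinates in a new direction, with a few directions held
fixed, is the idea behind Draisma's noetherianity theorem \cite{draisma}.

\subsection*{Organization of the paper}

\noindent{\bf Logical structure of the proofs:} (1) The jets of a limit are shown
to satisfy an equation with a small circuit. (2) The equation is made smooth.
(3) A smooth equation is turned into an exact circuit. The depth restriction
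enters only in step (1). Theorem~\ref{tnatural} takes that step as a hypothesis.

\noindent{\bf Organization of the sections:} The three steps occupy
Sections~\ref{srank}, \ref{ssmooth}, and \ref{scircuits}.
Section~\ref{sproofs} deduces the main results, apart from the case of small
characteristic, which is treated in Section~\ref{ssmall}. Section~\ref{sdiscuss}
describes what remains open.

\section{A rank bound for constant depth circuits}\label{srank}

In this section we construct the matrix and bound its rank. The characteristic is
arbitrary.

\subsection{The matrix}\label{smatrix}

Given $s\ge4$ and $h\ge1$, put
\begin{equation}\label{eparam}
\begin{array}{llll}
t_0=\lceil\log s\rceil^{8h}, & t_i=t_0^{25^i}, & b=t_h, & a=\lfloor\sqrt2\,b\rfloor,\\[2pt]
d=a+b, & k=d^3+1, & m=2k. &
\end{array}
\end{equation}
Note that $t_0\ge256^h$. Write $\zeta=(u_1,\ldots,u_k,w_1,\ldots,w_k)$, and
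bigrade $K[\zeta]$ by the degrees in $u$ and $w$. The component of $g$ of
bidegree $\sigma$ is denoted by $g_\sigma$. Let
$\cB=\{0,\ldots,a\}\times\{0,\ldots,b\}$, so that $|\cB|\le d^2$. The
{\em imbalance} of a bidegree is the linear function
\[ \theta(i,j)=\sqrt2\,j-i. \]
For $(i,j)\ne0$ we have $|\theta(i,j)|=|2j^2-i^2|/(\sqrt2 j+i)$, and the
numerator is a positive integer. Hence
\begin{equation}\label{edioph}
|\theta(\sigma)|\ge \frac1{2|\sigma|}\qquad\mbox{for } \sigma\ne0 .
\end{equation}

Consider the vector space with a basis of symbols $[A,B]$, where $A,B\in\N^k$.
Let $w_i$ send $[A,B]$ to $[A,B+e_i]$. Let $u_i$ send it to $[A-e_i,B]$ if
$A_i>0$, and to zero otherwise. These operators commute, so $K[\zeta]$ acts on
the space. Put $\mu=2^{\sqrt2}$, $\alpha=d^3$, and
$\beta=\lfloor d^3/(\mu-1)\rfloor$. For $(i,j)\in\cB$, let $V_{(i,j)}$ be spanned
by the symbols with $|A|=\alpha-i$ and $|B|=\beta+j$. A polynomial of bidegree
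$\sigma$ maps $V_\tau$ to $V_{\tau+\sigma}$.

Let $N=\dim V_0$. We claim that $N\le16^{d^3}$, and that
\begin{equation}\label{edim}
\tfrac12 N2^{\theta(\sigma)}\le\dim V_\sigma\le N2^{\theta(\sigma)}
\qquad\mbox{for }\sigma\in\cB .
\end{equation}
Indeed, there are $\binom{d^3+r}{r}$ vectors in $\N^k$ with sum $r$. This gives
the bound on $N$. The ratio of this count to the count for $r-1$ is $1+d^3/r$. So
increasing $i$ by one multiplies $\dim V_{(i,j)}$ by a number in
$[(1-2/d^2)/2,\ 1/2]$. Increasing $j$ by one multiplies it by a number in
$[(1-2/d^2)\mu,\ \mu]$. There are at most $d$ steps, and $(1-2/d^2)^d\ge1/2$.
This proves (\ref{edim}).

For $g\in K[\zeta]$, let $M(g):V_0\to V_{(a,b)}$ be the map given by $g_{(a,b)}$.
It depends linearly on $[g]_d$.

\begin{theorem}\label{trank}
If $f\in W[s,h]$ and $g\in\Jet(f)$, then $\rank M(g)\le N/4$.
\end{theorem}

\subsection{Relative rank}

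In the rest of this section we work in the quotient $Q$ of $K[\zeta]$ by the
monomials whose bidegree is outside $\cB$. Every element of $Q$ with zero
constant term is nilpotent. For $g\in Q$ of bidegree $\sigma\in\cB$, define
\[
\rho(g)=\max_{\tau,\ \tau+\sigma\in\cB}\
\frac{\rank(g:V_\tau\to V_{\tau+\sigma})}{N\,2^{\theta(\tau)+\theta(\sigma)/2}} .
\]
For any $g\in Q$, put
$R_e(g)=\sum_{\sigma\in\cB,\ |\sigma|\ge e}\rho(g_\sigma)$. Both $\rho$ and
$R_e$ are subadditive, and unchanged by non-zero scalar factors.

\begin{lemma}\label{lrho}
Let $y_1,\ldots,y_r\in Q$ have bidegrees $\sigma_1,\ldots,\sigma_r$.

\noindent(a) If $g$ is in the ideal generated by the $y_i$, then
$\rho(g_\sigma)\le\sum_i\rho(y_i)$ for every $\sigma$.

\noindent(b) $\rho(y_1\cdots y_r)\le 2^{-\sum_i|\theta(\sigma_i)|/2}$.
\end{lemma}

\proof (a) By subadditivity, it is enough to show $\rho(yy')\le\rho(y)$, for $y$
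and $y'$ of bidegrees $\sigma$ and $\sigma'$. We can apply $y$ either first or
last. So the rank of $yy'$ on $V_\tau$ is at most each of
\[
\rho(y)\,N2^{\theta(\tau)+\theta(\sigma)/2}\quad\mbox{and}\quad
\rho(y)\,N2^{\theta(\tau+\sigma')+\theta(\sigma)/2}.
\]
Their geometric mean is $\rho(y)N2^{\theta(\tau)+\theta(\sigma+\sigma')/2}$, as
required.

(b) Let $\sigma^-$ be the sum of the $\sigma_i$ with negative imbalance, and
$\sigma^+$ the sum of the others. Apply the factors of the first kind first. Then
the map on $V_\tau$ factors through $V_{\tau+\sigma^-}$. By (\ref{edim}), the
ratio defining $\rho$ is at most $2^{(\theta(\sigma^-)-\theta(\sigma^+))/2}$.
\qed

Call $g\in Q$ {\em $t$-split} if it has one of the following two forms.
\begin{enumerate}
\item It is a polynomial in elements $y_\tau$, with one element $y_\tau$ of
bidegree $\tau$ for each $\tau$ such that $0<|\tau|<t$.
\item It is a product of any number of factors $1+y$, where each $y$ is
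bihomogeneous of positive degree less than $t$.
\end{enumerate}
The next bound does not depend on the number of factors.

\begin{lemma}\label{lsplit}
If $t\ge256$, $g$ is $t$-split, and $|\sigma|\ge t^5$, then
$\rho(g_\sigma)\le2^{-t^2}$.
\end{lemma}

\proof In both cases we can write
\[ g_\sigma=\sum_{r}\ \prod_{0<|\tau|<t}E_{r,\tau}. \]
Here $r=(r_\tau)$ ranges over the non-negative integer vectors with
$\sum_\tau r_\tau\tau=\sigma$, and $E_{r,\tau}$ has bidegree $r_\tau\tau$. In the
first case this is the expansion in monomials. In the second, multiply out the
factors whose $y$ has a given bidegree $\tau$. All components of that product
have bidegrees that are multiples of $\tau$.

Put $e=|\sigma|$. There are fewer than $t^2$ bidegrees $\tau$, so at most
$(e+1)^{t^2}$ vectors $r$. Each has $\sum_\tau r_\tau\ge e/t$. By (\ref{edioph}),
$\sum_\tau|\theta(r_\tau\tau)|\ge e/(2t^2)$. Lemma~\ref{lrho} (b) now gives
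\[ \log\rho(g_\sigma)\le t^2\log(e+1)-\frac{e}{4t^2}. \]
The right side decreases for $e\ge t^5$. At $e=t^5$ it is at most $-t^2$, because
$t/4\ge\log(t^5+1)+1$ for $t\ge256$.
\qed

\subsection{Product gates}

\begin{lemma}\label{lproduct}
For $t\ge256$ and any $g_1,\ldots,g_r\in Q$,
\[
R_{t^{25}}(g_1\cdots g_r)\le d^2\Big(\sum_{i=1}^rR_t(g_i)+(rd^2+1)2^{-t^2}\Big).
\]
\end{lemma}

\proof Adding constants to the $g_i$ leaves the right side unchanged. Adding
generic constants cannot decrease the left side, by the semicontinuity of rank.
After rescaling, we can therefore assume that each $g_i$ has constant term one.

Let $P_i$ be the sum of the components of $g_i$ of degree less than $t$. There is
a factorization
\begin{equation}\label{ewitt}
P_i=\prod_{0\ne\tau\in\cB}(1+q_{i,\tau})
\end{equation}
in $Q$, where $q_{i,\tau}$ has bidegree $\tau$ and is a polynomial in the
components of $P_i$. To obtain it, suppose that $P-1$ has no terms of degree less
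than $e\ge1$. Then $P\prod_{|\tau|=e}(1+P_\tau)^{-1}-1$ has no terms of degree
less than $e+1$. The inverses are polynomials in the nilpotent elements $P_\tau$.
Start with $P=P_i$, and repeat this step for $e=1,\ldots,d$.

Each $q_{i,\tau}$ is $t$-split, of the first form. So
$\rho(q_{i,\tau})\le2^{-t^2}$ when $|\tau|\ge t^5$, by Lemma~\ref{lsplit}. The
product of the remaining factors,
\[ G=\prod_{i=1}^r\ \prod_{0<|\tau|<t^5}(1+q_{i,\tau}), \]
is $t^5$-split, of the second form. So $\rho(G_\sigma)\le2^{-t^2}$ when
$|\sigma|\ge t^{25}$.

By (\ref{ewitt}), the difference $g_1\cdots g_r-G$ lies in the ideal generated by
the $(g_i)_\tau$ with $|\tau|\ge t$ and the $q_{i,\tau}$ with $|\tau|\ge t^5$.
There are at most $rd^2$ generators of the latter kind. Apply
Lemma~\ref{lrho} (a), and sum over the at most $d^2$ bidegrees $\sigma$.
\qed

\subsection{Proof of Theorem~\ref{trank}}

For fixed $\xi$ and $\gamma$, the rank bound is a closed condition on $f$. So we
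can assume that $f$ has a circuit of size $\le s$ and product-depth $\le h$.
Substitute $x=\xi+\gamma\zeta$ at its leaves.

Let $\epsilon_i$ be the maximum of $R_{t_i}$ over the vertices of product-depth
$\le i$. Then $\epsilon_0=0$, since those vertices compute affine functions. A
vertex of product-depth $\le i$ computes an affine function plus a linear
combination of at most $s$ product gates. Each of these gates has at most $s$
inputs, of product-depth $\le i-1$. Lemma~\ref{lproduct} gives
\[
\epsilon_i\le2s^2d^4\big(\epsilon_{i-1}+2^{-t_0^2}\big),\qquad\mbox{and hence}\qquad
\epsilon_h\le(4s^2d^4)^h\,2^{-t_0^2}.
\]
Since $d\le3t_h$, we have $\log d\le2\cdot25^h\log t_0$. Also
$8h\,25^h\le256^h\le t_0$. Therefore
\[
3+h\log(4s^2d^4)\le\big(3+3h\lceil\log s\rceil\big)+8h\,25^h\log t_0
\le t_0+t_0\log t_0\le t_0^2 .
\]
Thus $\epsilon_h\le1/8$. Finally, $a+b\ge t_h$ and $0\le\theta(a,b)<1$. So
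$\rank M(g)\le\sqrt2\,N/8\le N/4$.
\qed

\section{Smooth equations}\label{ssmooth}

In this section we show how to get equations that can be solved for one of their
arguments.

\begin{defn}
A {\em smooth equation} for a set $Z\subseteq\cX$ is a polynomial $\Phi$ on $\cX$
that vanishes on $Z$ and has non-zero gradient at some point of $Z$. Its
{\em size} is $L(\Phi)$.
\end{defn}

\subsection{Determinantal equations}

We keep the notation of Section~\ref{smatrix}.

\begin{theorem}\label{tsmooth}
Let $Z\subseteq\cX$ be a non-empty set on which $\rank M\le N/4$. Then $Z$ has a
smooth equation of size $2^{O(d^4)}$, in any characteristic.
\end{theorem}

The proof uses an expansion property.

\begin{lemma}\label{lexpand}
Let $U\subseteq V_0$ be a subspace. Let $U'$ be the sum of the spaces $M(E)U$,
where $E$ ranges over the monomials of bidegree $(a,b)$. Then
\[ \frac{\dim U'}{\dim V_{(a,b)}}\ge\frac{\dim U}{\dim V_0}. \]
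\end{lemma}

\proof Order the symbols $[A,B]$ lexicographically. Let $\Lambda$ and $\Lambda'$
be the sets of leading symbols of the non-zero vectors in $U$ and $U'$. Their
cardinalities are $\dim U$ and $\dim U'$.

Suppose that $[A,B]\in\Lambda$ and $[A',B']\in V_{(a,b)}$, with $A'\le A$ and
$B'\ge B$ entry-wise. The monomial $u^{A-A'}w^{B'-B}$ kills some symbols and
translates the others by a fixed vector. It sends $[A,B]$ to $[A',B']$. Since
translation preserves the order, $[A',B']\in\Lambda'$.

So it suffices to choose $[A,B]$ and $[A',B']$ jointly at random, each uniform in
its basis, with $A'\le A$ and $B'\ge B$. Let $B$ be uniform among the vectors in
$\N^k$ with sum $r$. Add $e_i$ to it with probability $(B_i+1)/(r+k)$. The
probability of reaching a given $B^*$ is proportional to $\sum_iB^*_i=r+1$. So
the result is again uniform. Iterating this step produces $B'$ from $B$.
Independently, it produces $A$ from $A'$.
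\qed

\noindent{\em Proof of Theorem~\ref{tsmooth}:} Choose $g_0\in Z$ for which
$r=\rank M(g_0)$ is largest. Let $U=\ker M(g_0)$, so that $\dim U\ge3N/4$. By
Lemma~\ref{lexpand} and (\ref{edim}),
\[ \dim U'\ge\tfrac34\dim V_{(a,b)}\ge 3N/8>r. \]
So for some monomial $E$, the space $M(E)U$ is not contained in the image of
$M(g_0)$. We can then choose bases of $V_0$ and $V_{(a,b)}$ in which
\[
M(g_0)=\begin{pmatrix}I_r&0\\0&0\end{pmatrix}
\quad\mbox{and}\quad M(E)_{r+1,r+1}\ne0 .
\]
Let $\Phi(g)$ be the upper left $(r+1)\times(r+1)$ minor of $M(g)$. It vanishes
on $Z$ by the choice of $r$. Its derivative at $g_0$ in the direction $E$ is
$M(E)_{r+1,r+1}\ne0$. It is a determinant of order at most $N\le16^{d^3}$, whose
entries are linear forms in at most $(d+1)^m$ variables. This gives the size
bound.
\qed

\subsection{General equations}

In characteristic zero any equation will do. Here $d$ and $m$ are arbitrary.

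\begin{lemma}\label{lsmooth0}
Let $p=0$. If a non-zero polynomial $\Psi$ vanishes on a non-empty set
$Z\subseteq\cX$, then $Z$ has a smooth equation of size
$O(\deg\Psi\cdot(L(\Psi)+\dim\cX))$.
\end{lemma}

\proof Let $r\ge1$ be the least order of vanishing of $\Psi$ at a point of $Z$,
attained at $g_0$. Choose $E\in\cX$ such that $t^r$ occurs in $\Psi(g_0+tE)$. Let
$\Phi(g)$ be the coefficient of $t^{r-1}$ in $\Psi(g+tE)$. It vanishes on $Z$.
Its derivative at $g_0$ in the direction $E$ is $r$ times the coefficient of
$t^r$ in $\Psi(g_0+tE)$, and so is non-zero. Interpolation in $t$ gives the size
bound.
\qed

\section{From equations to circuits}\label{scircuits}

In this section we prove the following result. The integers $d,m\ge1$ in
(\ref{ejet}) are now arbitrary.

\begin{theorem}\label{tcircuit}
Suppose that $p=0$ or $p>d$. Let $f\in K[x_1,\ldots,x_n]$ be reduced, of degree
$\le D$. If $\Jet(f)$ has a smooth equation of size $S$, then
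\[ L(f)\le\big(S\,(n+1)^d\,(D+d+1)^m\big)^{O(1)}. \]
\end{theorem}

An {\em operation} will mean an addition, subtraction, multiplication, or
division in the field $K(x)$. Constants from $K$ are free. By Strassen's theorem
\cite{strassen}, a polynomial of degree $\le D$ that is obtained from
$x_1,\ldots,x_n$ in $S$ operations has a circuit, without divisions, of size
$\poly(S,n,D)$.

We shall also compute in rings
$K(x)[z_1,\ldots,z_l]/(z_1^{r_1},\ldots,z_l^{r_l})$, storing the coefficients of
each element. An element is a unit when its coefficient of $z^0$ is non-zero. By
linear algebra, a product or the inverse of a unit then costs a number of
operations polynomial in $r_1\cdots r_l$.

\subsection{Integration}

Write $\partial_i$ for $\partial/\partial x_i$.

\begin{lemma}\label{lintegrate}
Let $U=(U_1,\ldots,U_T)$ be a tuple of reduced polynomials of degree $\le D$.
Suppose that all the derivatives $\partial_iU_j$ can be obtained from
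$U_1,\ldots,U_T$ in $S$ operations. Then $L(U_j)\le\poly(S,T,n,D)$ for each $j$.
\end{lemma}

\proof Choose a point at which all intermediate results of the given computation
are defined, and all its divisors are non-zero. Translation preserves
reducedness, so we can take this point to be the origin. The computation then
takes place in the local ring $\cal O$ of the origin, and divides only by units.

Let $x^{[i]}=(x_1,\ldots,x_i,0,\ldots,0)$. The entries of $U(x^{[0]})$ are
constants. Suppose that $U(x^{[i-1]})$ has been computed, and write
\[ U(x^{[i-1]}+te_i)=\sum_j c_jt^j . \]
Here $j\le D$, and $j<p$ if $p>0$. We know $c_0$. Suppose that we know
$c_0,\ldots,c_{j-1}$. The substitution $x\mapsto x^{[i-1]}+te_i$ defines a ring
homomorphism ${\cal O}\to K(x)[t]/(t^j)$. So we can run the given computation in
the latter ring. It returns $(\partial_iU)(x^{[i-1]}+te_i)$ modulo $t^j$. The
coefficient of $t^{j-1}$ in this is $jc_j$, and $j\ne0$ in $K$. Thus we obtain
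all the $c_j$. Setting $t=x_i$ gives $U(x^{[i]})$.

Each of the at most $nD$ rounds adds $\poly(S,T,D)$ operations. We finish with
Strassen's theorem.
\qed

\subsection{Proof of Theorem~\ref{tcircuit}}

We construct a tuple $U$ that contains $f$ and satisfies the hypothesis of
Lemma~\ref{lintegrate}.

\medskip
\noindent{\bf Choice of directions.} Let $\Phi$ be the smooth equation, with
non-zero gradient at $g_0\in\Jet(f)$. Since $p=0$ or $p>d$, the $d$-th powers of
linear forms span $\cX$. So the derivative of $\Phi$ at $g_0$ in the direction of
one such power is non-zero. The set $\Jet(f)$ is stable under linear changes of
$\zeta$. Hence we can assume that this power is $\zeta_m^d$, at the cost of
$O((\dim\cX)^2)$ extra gates and edges. Let $\Phi'$ be the partial derivative of
$\Phi$ with respect to the coefficient of $\zeta_m^d$. Then $\Phi'(g_0)\ne0$.

Write $g_0=[f(\xi+\gamma\zeta)]_d$. Let $Y$ consist of the first $m-1$ columns of
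$\gamma$. Introduce variables $z=(z_1,\ldots,z_{m-1})$, and put
$\zeta'=(\zeta_1,\ldots,\zeta_{m-1})$. For $v\in K^n$, define
\[
F(x,z)=f(x+Yz),\qquad J_v(x,z)=[F(x+\zeta_mv,\ z+\zeta')]_d .
\]
Every value of $J_v$ belongs to $\Jet(f)$. Therefore
\begin{equation}\label{epde}
\Phi(J_v(x,z))=0
\end{equation}
identically in $x$ and $z$. For $j+|\kappa|=d$, the coefficient of
$\zeta_m^j(\zeta')^\kappa$ in $J_v$ is
\begin{equation}\label{ecoef}
\sum_{|\nu|=j}v^\nu\,\partial_z^{(\kappa)}\partial_x^{(\nu)}F .
\end{equation}

Let $c_v(x,z)=\Phi'(J_v(x,z))$. As a polynomial in $v$, $c_v(\xi,0)$ is non-zero,
since its value at the last column of $\gamma$ is $\Phi'(g_0)$. The monomials
$v^\nu$ with $|\nu|=d$ are linearly independent on every non-empty open subset of
$K^n$. So we can choose a set $H\subseteq K^n$ such that $c_v(\xi,0)\ne0$ for
$v\in H$, and the matrix $(v^\nu)_{v\in H,\ |\nu|=d}$ is square and invertible.

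\medskip
\noindent{\bf The first order system.} Let $U$ list the coefficients, with
respect to $z$, of the polynomials $\partial_x^{(\nu)}F$ with $|\nu|\le d$. It
has at most $(n+1)^d(D+1)^m$ entries. They are reduced polynomials in $x$ of
degree $\le D$, and $f$ is one of them.

If $|\nu|<d$, then
$\partial_i\partial_x^{(\nu)}F=(\nu_i+1)\partial_x^{(\nu+e_i)}F$ can be read off
from $U$. To treat the case $|\nu|=d$, differentiate (\ref{epde}) with respect to
$x_i$. The chain rule gives
\begin{equation}\label{echain}
c_v\cdot\sum_{|\nu|=d}v^\nu\,\partial_i\partial_x^{(\nu)}F=-G_{v,i}.
\end{equation}
Here $G_{v,i}$ is a sum over the coefficients (\ref{ecoef}) with $j<d$. Each
summand is $\partial_i$ of that coefficient, times the corresponding partial
derivative of $\Phi$ at $J_v$.

The operators $\partial_z^{(\kappa)}$ act $K$-linearly on the coefficients with
respect to $z$. So $J_v$ is linear in $U$, and so is $\partial_i$ of
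(\ref{ecoef}) when $j<d$. Each partial derivative of $\Phi$ has a circuit of size
$O(L(\Phi))$. Hence we can compute $c_v$ and $G_{v,i}$ from $U$ in the ring
\[ K(x)[z]/(z_1^{D+1},\ldots,z_{m-1}^{D+1}). \]
For $v\in H$, the element $c_v$ is a unit of this ring, because $c_v(x,0)\ne0$.
Dividing by it gives the sum in (\ref{echain}). Nothing is lost by the
truncation, since that sum has degree $\le D$ in $z$. Inverting the constant
matrix $(v^\nu)$ now gives each $\partial_i\partial_x^{(\nu)}F$ with $|\nu|=d$.

We have $\dim\cX\le(d+1)^m$ and $|H|\le(n+1)^d$. So the number of operations used
is polynomial in $S(n+1)^d(D+d+1)^m$. Lemma~\ref{lintegrate} completes the proof.
\qed

\section{Small circuits for limits}\label{sproofs}

In this section we deduce the results stated in Section~\ref{sintro}.

\subsection{Proof of Theorem~\ref{tmain} when $p=0$ or $p>d$}\label{smainproof}

Take $d$ and $m$ as in (\ref{eparam}). By Theorems~\ref{trank} and \ref{tsmooth},
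$\Jet(f)$ has a smooth equation of size $2^{O(d^4)}$. We have $n\le s$,
$\deg f\le s^h$, $m=O(d^3)$, and $h\log s\le d$. So Theorem~\ref{tcircuit} gives
$L(f)\le2^{d^{O(1)}}$. Since $d\le3\lceil\log s\rceil^{8h25^h}$, this is the
stated bound.
\qed

\subsection{Proof of Corollary~\ref{cnnl}}

By Definition 5.1 in \cite{GCT5}, $W_n$ is the closure of the image of a map
$v\mapsto(f_j(v))_j$, with homogeneous $f_j$. Its defining circuit has $\poly(n)$
size and computes $F_n(v,x)=\sum_jf_j(v)g_j(x)$, where the $g_j$ are linearly
independent. The polynomial associated with a point $w\in W_n$ is
$F_w=\sum_jw_jg_j$. It lies in the closure of the set of polynomials
$F_n(v,\cdot)$. By Theorem~\ref{tmain}, it has a circuit of quasi-polynomial
size.

The same is then true of every difference $F_w-F_{w'}$. The standard hypothesis
supplies, in quasi-polynomial time, a set of points at which any two distinct
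polynomials $F_w$ can be told apart. This is the only property of the hitting set
that is used to construct a separating, strict system of parameters in Section
5.4 of \cite{GCT5}.
\qed

\subsection{Proof of Theorem~\ref{tnatural}}

Let $f$ have $n\le s$ variables and degree $\le s$, and be a limit of circuits of
size $s$. Take $d=m$ in (\ref{ejet}). An affine substitution, followed by the
extraction of a homogeneous part, turns a circuit of size $s$ into one of size at
most $csm^3$, for an absolute constant $c$. So every jet of $f$ is a limit of
forms with circuits of that size.

Choose a large enough $m$ with $\lambda(m)\ge csm^3$. The efficient equation for
this $m$ vanishes on $\Jet(f)$. By Lemma~\ref{lsmooth0}, $\Jet(f)$ has a smooth
equation of size $2^{O(m)}$. By Theorem~\ref{tcircuit}, $L(f)\le(s+m)^{O(m)}$. In
case (a) we can take $m=s^{o(1)}$. In case (b) we can take $m=(\log s)^{O(1)}$.
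\qed

\section{Extension to small characteristic}\label{ssmall}

If $0<p\le d$, the $d$-th powers of linear forms need not span $\cX$, and the
choice of directions in Section~\ref{scircuits} breaks down. In this section we
replace it by using one equation for each small set of variables.

\begin{theorem}\label{tsmall}
Let $0<p\le d$. Let $f\in K[x_1,\ldots,x_n]$ be reduced, of degree $\le D$.
Suppose that every non-empty subset of $\Jet(f)$ has a smooth equation of size
$\le S$. Then
\[ L(f)\le\big(S\,(n+1)^{md^3}(D+1)\big)^{O(1)}. \]
\end{theorem}

\proof Put $e=mdp^2\le md^3$. Let $U$ list the derivatives $\partial^{(\nu)}f$
with $|\nu|<e$. They are reduced, and there are at most $(n+1)^e$ of them. By
Lemma~\ref{lintegrate}, it suffices to compute from $U$ the derivatives
$\partial^{(\nu)}f$ with $|\nu|=e$.

\medskip
\noindent{\bf The equations.} For each set $I\subseteq\{1,\ldots,n\}$ with $md$
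elements, fix a map $\pi:I\to\{1,\ldots,m\}$ whose fibres have $d$ elements each.
Define
\[
J_I(x)=\sum_\kappa\partial^{(\kappa)}f(x)\,\zeta^{\pi(\kappa)},\qquad
\zeta^{\pi(\kappa)}=\prod_{i\in I}\zeta_{\pi(i)}^{\kappa_i}.
\]
Here, and below, $\kappa$ ranges over the vectors supported in $I$ with
$|\kappa|=d$. This is the jet of $f$ obtained by adding $\zeta_{\pi(i)}$ to $x_i$
for each $i\in I$. Let $\Phi_I$ be a smooth equation for the set of its values.
Let $c_\kappa(x)$ be the partial derivative of $\Phi_I$ with respect to the
coefficient of $\zeta^{\pi(\kappa)}$, evaluated at $J_I(x)$.

Every monomial of degree $d$ in $\zeta$ equals $\zeta^{\pi(\kappa)}$ for some
$\kappa$ with entries in $\{0,1\}$. So, by smoothness, there is such a vector
$\kappa_I$ for which $c_{\kappa_I}$ is a non-zero polynomial. All the $c_\kappa$
can be computed from $U$, since $d<e$.

\medskip
\noindent{\bf A triangular system.} We treat the vectors $\nu$ with $|\nu|=e$ in
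decreasing order of $\sum_i\nu_i^2$. If some $\nu_i\ge p$, then
$\partial^{(\nu)}f=0$, because $f$ is reduced. Otherwise $\nu$ has at least
$e/p=mdp$ non-zero entries. So there is a set $I$ of $md$ indices on which $\nu$
takes a constant value $r$, with $0<r<p$.

Put $\eta=\nu-\kappa_I$. Then $\eta\ge0$ and $|\eta|=e-d>0$. Work in the ring
\[ K(x)[\varepsilon_1,\ldots,\varepsilon_n]/
(\varepsilon_1^{\eta_1+1},\ldots,\varepsilon_n^{\eta_n+1}), \]
whose dimension over $K(x)$ is at most $2^e$. In this ring,
\[ J_I(x+\varepsilon)=J'+\varepsilon^\eta\,\partial^{(\eta)}J_I(x), \]
where $J'$ involves only derivatives of $f$ of order less than $e$. Thus $J'$ is
linear in $U$. Every $\varepsilon_i$ annihilates $\varepsilon^\eta$. So the
coefficient of $\varepsilon^\eta$ in the identity
$\Phi_I(J_I(x+\varepsilon))=0$ gives
\begin{equation}\label{etriangular}
\sum_\kappa c_\kappa\,\prod_i\binom{\eta_i+\kappa_i}{\kappa_i}\,
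\partial^{(\eta+\kappa)}f=-G,
\end{equation}
where $G$ is the coefficient of $\varepsilon^\eta$ in $\Phi_I(J')$. We can
compute $G$ from $U$.

The term of (\ref{etriangular}) with $\kappa=\kappa_I$ is
$c_{\kappa_I}r^d\,\partial^{(\nu)}f$, and $c_{\kappa_I}r^d\ne0$. For any other
$\kappa$, the vector $\eta+\kappa$ agrees with $\nu$ outside $I$. On $I$ it has
the same sum as $\nu$, but it is not constant. Its sum of squares is therefore
strictly larger than that of $\nu$, and $\partial^{(\eta+\kappa)}f$ has already
been computed. So we can solve (\ref{etriangular}) for $\partial^{(\nu)}f$.

The total number of operations is polynomial in $S$ and $(n+1)^e$.
\qed

\noindent{\em Proof of Theorem~\ref{tmain} when $0<p\le d$:} By
Theorems~\ref{trank} and \ref{tsmooth}, the hypothesis of Theorem~\ref{tsmall}
holds with $S=2^{O(d^4)}$. Hence $L(f)\le2^{d^{O(1)}}$, as in
Section~\ref{smainproof}.
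\qed

\section{Discussion}\label{sdiscuss}

We close with the limitations of Theorem~\ref{tmain}.

First, the bound is quasi-polynomial, and we have made no attempt to optimize
$C$. A polynomial bound, even for $h=1$, would have consequences at every depth.
In characteristic zero, a polynomial of degree $D$ with a circuit of size $s\ge D$
has a depth three circuit of size $s^{O(\sqrt D)}$ \cite{GKKS3,tavenas}. This
passes to limits. So such a bound would give exact circuits of size
$n^{O(\sqrt D)}$ for all of $\overline{\VP}$.

Second, the exact circuits that we construct do not have constant depth. We do
not know if the class of constant depth circuits of quasi-polynomial size is
itself closed under limits.

Third, our method needs a restriction on $f$ in positive characteristic. If $q>d$
is a power of $p$, then all jets of $f(x_1^q,\ldots,x_n^q)$ are zero, whatever
the complexity of $f$.

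Finally, we have not settled Mulmuley's conjecture that the orbit closure of the
determinant contains families outside VP. Theorem~\ref{tmain} shows where
witnesses of more than quasi-polynomial complexity cannot be found: in
characteristic zero, they are not limits of small constant depth circuits. This
excludes, for example, the secant varieties of the Chow variety and the orbit
closures of the elementary symmetric polynomials. Theorem~\ref{tnatural} shows
what a witness of complexity $2^{n^\epsilon}$ would entail. Its existence would
imply that there is no superpolynomial $\lambda$ for which circuits of size
$\lambda(m)$ have efficient equations. Thus a very hard point on the boundary
would force the equations of these varieties to be hard as well.

\end{document}
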